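\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Lo}{\mathcal L}
\newcommand{\Po}{\mathcal P}
\newcommand{\Ao}{\mathcal A}
\newcommand{\Qo}{\mathcal Q}
\newcommand{\So}{\mathcal S}
\newcommand{\Data}{\mathcal D}
\newcommand{\Wo}{\mathbf W}
\newcommand{\Uo}{\mathbf U}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\supp}{supp}

\title{Uniqueness for the Dynamic Inverse Problem of\\ Isotropic Elasticity via Full Field Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

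\begin{document}
\maketitle

\begin{abstract}
The dynamic inverse problem of elasticity asks whether waves observed outside a body determine its Lam\'e parameters and its density. For the scalar wave equation the corresponding question has been settled without any condition on the rays. For elastic waves, the known answers need geometric hypotheses such as simplicity or a convex foliation. We remove these hypotheses in three dimensions. We first prove that a smooth isotropic medium is determined by exterior pictures, taken at two instants, of the waves released from rest. The initial displacement inside the body need not be known. We then deduce that the Dirichlet-to-Neumann map determines all three parameters as soon as the observation time exceeds twice the shear depth of the body. Caustics and trapped rays are allowed.
\end{abstract}

\section{Introduction}

We study the initial value problem of isotropic elastodynamics
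\begin{equation}\label{eq:forward}
\left\{\begin{aligned}
&\rho(x)\,\partial_t^2u(x,t)-\Lo u(x,t)=0 &&\text{for }(x,t)\in\R^3\times\R\\
&u(x,0)=f(x) &&\text{for }x\in\R^3\\
&\partial_tu(x,0)=0 &&\text{for }x\in\R^3,
\end{aligned}\right.
\end{equation}
where $\Lo u=\dive\bigl(\lambda(\dive u)\Id+\mu(\nabla u+\nabla u^{\mathsf T})\bigr)$. A \emph{medium} is a triple $(\lambda,\mu,\rho)$ of real smooth functions, constant outside a compact set, with
\begin{equation}\label{eq:positive}
\rho>0,\qquad \mu>0,\qquad 3\lambda+2\mu>0 .
\end{equation}
Put $m\coloneqq\lambda+2\mu$. Since $\lambda+\mu>0$, the shear speed $c_S=\sqrt{\mu/\rho}$ is everywhere smaller than the pressure speed $c_P=\sqrt{m/\rho}$. Displacements take values in $\C^3$, and the dot denotes the bilinear product.

The operator $A\coloneqq-\rho^{-1}\Lo$ is self-adjoint and nonnegative in $L^2(\R^3,\rho\,dx)$, and $A^k$ has domain $H^{2k}$. The solution of \eqref{eq:forward} is $u(\cdot,t)=C(t)f$ with $C(t)\coloneqq\cos(t\sqrt A)$. It is even in $t$. For $f\in C_c^\infty(\R^3)$ it is smooth and propagates with finite speed.

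The body is a bounded domain $\Omega$ with exterior $E\coloneqq\R^3\setminus\bar\Omega$. Its \emph{shear depth} is
\[
T_S\coloneqq\sup_{x\in\Omega}\dist_S(x,E),
\]
where $\dist_S$ is the distance of the metric $c_S^{-2}dx^2$. This number is finite for every medium. When two media are compared, the index $j=1,2$ marks the objects belonging to each.

\subsection*{Boundary data and full field data}

The classical data of the inverse problem are given by the Dirichlet-to-Neumann map $\Lambda_T$. It sends a displacement prescribed on $\partial\Omega\times[0,T]$ to the resulting traction. The question is whether $\Lambda_T$ determines an arbitrary smooth medium in $\Omega$. Theorem~\ref{thm:DN} shows that it does when $T$ exceeds twice the shear depth.

We reach this result through a different kind of data. In full field photoacoustic tomography one records the wave on all of $E$, but at one time only. Nguyen, Haltmeier, Kowar and Do \cite{NHKD} showed that, for a known sound speed, such a picture determines a source inside $\Omega$, although the velocity at that time is not recorded. Following them, we introduce the exterior single time transform and the associated data set
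\begin{align*}
\Wo_Tf&\coloneqq (C(T)f)|_E,\\
\Data_T&\coloneqq\bigl\{(f|_E,\Wo_Tf)\mid f\in C_c^\infty(\R^3)\bigr\}.
\end{align*}
The set $\Data_T$ does not record $f|_\Omega$. Theorem~\ref{thm:main} shows that it determines the medium if $T>T_S$, for a convex body in a known homogeneous background.

The proof has two parts. In Section~\ref{sec:single} we carry the injectivity theorem of \cite{NHKD} over to elastic waves and give it a new use. Because $C(T)$ commutes with the local operator $A$, injectivity lets us transfer time harmonic waves of \emph{every complex frequency} from one medium to another medium with the same data. In Section~\ref{sec:medium} we apply this to exponentially growing solutions whose squared frequency is proportional to the rate of growth. In this regime the two wave speeds enter the amplitude equation but not the phase. No rays have to be followed, and therefore no condition on them is needed.

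\subsection*{Related work}

For the acoustic equation, the boundary control method \cite{Be} recovers the speed without geometric assumptions. The presence of two speeds has obstructed its extension to the Lam\'e system; see \cite{BL,ISY}. Rachele determined the jets of $\lambda,\mu,\rho$ at the boundary \cite{Ra1}. For simple metrics she also determined the speeds \cite{Ra2} and, away from $\lambda=2\mu$, the density \cite{Ra3}. Stefanov, Uhlmann and Vasy \cite{SUV} and Bhattacharyya \cite{Bh} obtained corresponding results under a convex foliation condition. Recently, Ilmavirta, Saksala and Yan \cite{ISY} compared an arbitrary medium with a homogeneous one, and Uhlmann and Zhai \cite{UZ} treated non-trapping speeds by means of nonlinear waves. To the best of our knowledge, uniqueness for two arbitrary smooth media in the linear problem has not been proved before. The static problem does not involve the density, and the classical results on it \cite{NU,ER} assume that $\nabla\mu$ is small. We use no uniqueness theorem for the static problem.

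Several of our tools are due to others. Exponentially growing solutions come from \cite{SU}, and convexified Carleman weights from \cite{KSU}. Reductions of the Lam\'e system to systems with scalar principal part appear in \cite{AITY,ER}. At zero frequency, our $2\times2$ amplitude system is a form of the one studied by Eskin and Ralston \cite{ER}. The idea of applying Liouville's theorem to a gauge that depends holomorphically on a null direction is due to Eskin \cite{Es}. The continuation in time in Section~\ref{sec:boundary} is a version of a result of Belishev and Lasiecka \cite{BL}. What we add is the transfer of waves from single time data, and the use of the scaled frequency as a further homogeneous variable in Eskin's argument.

\section{The exterior single time transform}\label{sec:single}

\subsection{Injectivity}

We need the unique continuation theorem for the Lam\'e system with time independent coefficients. Its local form is due to Eller, Isakov, Nakamura and Tataru \cite{EINT}; for the following global form see \cite{ET,BL}.

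\begin{lemma}\label{lem:ucp}
Let $u\in C^\infty(\R^3\times(-\tau,\tau))$ solve $\rho\,\partial_t^2u=\Lo u$ and vanish on $E\times(-\tau,\tau)$. Then $u(x,0)=0$ whenever $\dist_S(x,E)<\tau$.
\end{lemma}

The next lemma says that one exterior picture of an outgoing wave contains its whole exterior history. It plays the role of the support argument in \cite[Section~2.1]{NHKD}.

\begin{lemma}\label{lem:picture}
Let $\Omega$ be convex, let $c>0$, and let $w\in C^\infty(\R^3\times[0,T])$ have compact support. Suppose that $\partial_t^2w=c^2\Delta w$ on $E\times[0,T]$ and that $w(\cdot,0)$, $\partial_tw(\cdot,0)$ and $w(\cdot,T)$ vanish on $E$. Then $w=0$ on $E\times[0,T]$.
\end{lemma}

\begin{proof}
Fix a unit vector $\omega$ and put $s_0=\sup_{x\in\Omega}x\cdot\omega$. The plane integrals $q(s,t)=\int_{x\cdot\omega=s}w(x,t)\,dS$ satisfy $\partial_t^2q=c^2\partial_s^2q$ on $(s_0,\infty)\times[0,T]$.

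The function $\partial_tq+c\,\partial_sq$ is constant on the lines $s+ct=\text{const}$. Followed backward in time, these lines stay in the half strip and reach $t=0$. Hence $\partial_tq+c\,\partial_sq=0$, so $q$ is constant on the lines $s-ct=\text{const}$. Followed forward in time, those stay in the half strip and reach $t=T$. Hence $q=0$.

Thus $w(\cdot,t)$ integrates to zero over every plane disjoint from the convex set $\bar\Omega$. By the support theorem for the Radon transform \cite[Chapter~I]{He}, it vanishes on $E$.
\end{proof}

\begin{theorem}[Injectivity of the single time transform]\label{thm:inj}
Let $\Omega$ be convex, let the medium be constant on $E$, and let $T>T_S$. If $f\in C_c^\infty(\R^3)$ is supported in $\bar\Omega$ and $\Wo_Tf=0$, then $f=0$.
\end{theorem}

\begin{proof}
Let $u=C(t)f$. On $E$ we have $\rho\,\partial_t^2u=\mu\Delta u+(\lambda+\mu)\nabla\dive u$ with constant coefficients. Lemma~\ref{lem:picture} applies to $\dive u$ with $c=c_P$ and gives $\dive u=0$ on $E\times[0,T]$. It then applies to each component of $u$ with $c=c_S$. Since $u$ is even in time, $u=0$ on $E\times[-T,T]$. Lemma~\ref{lem:ucp} gives $f=0$.
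\end{proof}

\subsection{Transfer of time harmonic waves}

Write $B_R$ for the open ball of radius $R$ centered at the origin.

\begin{proposition}\label{prop:transfer}
Let $\Omega$ be convex and let two media be equal to the same constants on $E$. Suppose that $T>T_{S,2}$ and $\Data_{T,1}\subseteq\Data_{T,2}$. Then there is a ball $B_R\supset\bar\Omega$ with the following property.
\begin{itemize}
\item[\textup{(T)}] For every $z\in\C$ and every smooth solution of $(\Lo_1+z\rho_1)u_1=0$ in $B_{R+1}$, there is a smooth solution of $(\Lo_2+z\rho_2)u_2=0$ in $B_R$ with $u_2=u_1$ on $B_R\setminus\bar\Omega$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $R$ so large that no wave of the homogeneous background can travel from $\partial B_R$ to $\bar\Omega$ in time $T$. Take $\chi\in C_c^\infty(B_{R+1})$ with $\chi=1$ on $B_R$, and set
\[
f_1=\chi u_1,\qquad \varphi=(A_1-z)f_1 .
\]
Then $\varphi=0$ on $B_R$. The wave generated by $\varphi$ does not reach $\bar\Omega$ up to time $T$, so $\Wo_{T,1}\varphi=\Wo_{T,2}\varphi$.

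By assumption there is $f_2\in C_c^\infty(\R^3)$ with $f_2=f_1$ on $E$ and $\Wo_{T,2}f_2=\Wo_{T,1}f_1$. The function $\varphi'=(A_2-z)f_2-\varphi$ is supported in $\bar\Omega$. Now $C_j(T)$ commutes with $A_j$, and on $E$ both $A_j$ equal the same differential operator $A_0$. Therefore
\[
\Wo_{T,2}\varphi'=(A_0-z)\Wo_{T,2}f_2-\Wo_{T,1}\varphi
=(A_0-z)\bigl(\Wo_{T,2}f_2-\Wo_{T,1}f_1\bigr)=0 .
\]
Theorem~\ref{thm:inj} gives $\varphi'=0$. So $u_2=f_2|_{B_R}$ has the required properties.
\end{proof}

\section{Determination of the medium}\label{sec:medium}

Throughout this section, $\theta\in\C^3\setminus\{0\}$ satisfies $\theta\cdot\theta=0$, and $\kappa\in\C$ is arbitrary. We put
\[
D\coloneqq\theta\cdot\nabla,\qquad z\coloneqq\kappa/h,
\]
where $h>0$ will tend to zero. The vectors $\operatorname{Re}\theta$ and $\operatorname{Im}\theta$ are orthogonal and of equal length. Thus $D$ is a Cauchy--Riemann operator in each plane parallel to them. Let $y$ be a linear function whose level sets are these planes; then $D$ commutes with multiplication by functions of $y$. Norms without an index are $L^2$ norms.

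\subsection{Two auxiliary estimates}

Consider a system with smooth matrix coefficients of the form
\begin{equation}\label{eq:class}
\Po=\Delta+\sum_{k=1}^3\Ao_k\partial_k+\Ao_0+z\Qo .
\end{equation}
Set $\Ao(\theta)=\sum_{k=1}^3\theta_k\Ao_k$ and $\Po_h=e^{-\theta\cdot x/h}\,\Po\,e^{\theta\cdot x/h}$. Because $\theta\cdot\theta=0$,
\begin{equation}\label{eq:conj}
\Po_h=h^{-1}\bigl(2D+\Ao(\theta)+\kappa\Qo\bigr)+\Delta+\sum_{k=1}^3\Ao_k\partial_k+\Ao_0 .
\end{equation}
The formal transpose $\Po^{\mathsf T}$ is again of the form \eqref{eq:class}, with $-\Ao(\theta)^{\mathsf T}$ and $\Qo^{\mathsf T}$ in place of $\Ao(\theta)$ and $\Qo$.

\begin{lemma}\label{lem:carleman}
Fix $\theta$, $\kappa$ and a ball $B$. For small $h$ the following hold, with constants independent of $h$.
\begin{enumerate}
\item[\textup{(a)}] $\norm{V}\le Ch\norm{\Po_hV}$ for all $V\in C_c^\infty(B)$.
\item[\textup{(b)}] For $g\in L^2(B)$ there is a solution of $\Po_hV=g$ in $B$ with $\norm V\le Ch\norm g$.
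\item[\textup{(c)}] If $V$ is smooth, $\Po_hV=g$ in $B$ and $K\subset B$ is compact, then
$h\norm{\nabla V}_{L^2(K)}\le C_K(\norm V+h^2\norm g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) After a rotation and a rescaling of $h$ we may assume $\operatorname{Re}\theta=(1,0,0)$. For $N\ge1$ let
\[
\Phi(x_1)=-x_1/h+Nx_1^2/2,\qquad w=e^{\Phi+\theta\cdot x/h}V,
\]
so that $|w|=e^{Nx_1^2/2}|V|$. The operator $\Delta_\Phi=e^\Phi\Delta e^{-\Phi}$ has symmetric part $\Delta+\Phi'^2$ and antisymmetric part $-2\Phi'\partial_1-N$. Their commutator gives
\[
\norm{\Delta_\Phi w}^2\ge4N\norm{\partial_1w}^2+4N\norm{\Phi'w}^2 .
\]
For $h\le h_0(N)$ we have $1/(2h)\le|\Phi'|\le2/h$ on $B$. Using also $\norm{\nabla w}^2=\norm{\Phi'w}^2-\operatorname{Re}\langle\Delta_\Phi w,w\rangle$, and decreasing $h_0(N)$, we obtain
\[
h^{-1}\norm w+\norm{\nabla w}\le3N^{-1/2}\norm{\Delta_\Phi w}.
\]
The other terms of $e^\Phi\Po e^{-\Phi}w$ have norm at most $C_0(h^{-1}\norm w+\norm{\nabla w})$, with $C_0$ independent of $N$. They are absorbed once $N$ is fixed large enough.

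(b) Apply (a) to $\Po^{\mathsf T}$ and $-\theta$, and use the Hahn--Banach theorem.

(c) Multiply the equation by $h^2\chi^2\bar V$, with a cutoff $\chi$ equal to one on $K$, and integrate by parts.
\end{proof}

\begin{lemma}\label{lem:dbar}
Let $N$ be a smooth square matrix function on $\R^3$ and let $B$ be a ball.
\begin{enumerate}
\item[\textup{(a)}] If $Z\in L^2$ has compact support in $B$ and $(2D+N)Z\in H^k$, then $Z\in H^k$ and
\[
\norm Z_{H^k}\le C_k\norm{(2D+N)Z}_{H^k}.
\]
The constant is locally uniform in $\theta$ and depends on $N$ only through a local $C^k$ bound. In particular, $(2D+N)Z=0$ implies $Z=0$.
\item[\textup{(b)}] Every $y_0$ has an open neighborhood $I$ such that $(2D+N)Y=0$ has a smooth invertible matrix solution on $B\cap\{y\in I\}$.
\item[\textup{(c)}] If $N$ is scalar and $g$ is smooth near $\bar B$, then $(2D+N)v=g$ has a solution that is smooth near $\bar B$.
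\end{enumerate}
\end{lemma}

\begin{proof}
(a) The operator $P=e^{a|x|^2/2}De^{-a|x|^2/2}=D-a\,\theta\cdot x$ satisfies $[P^*,P]=2a|\theta|^2$. Hence $\norm{Pw}^2\ge2a|\theta|^2\norm w^2$ for $w\in C_c^\infty$. For large $a$ the term $N$ is absorbed, and mollification gives the case $k=0$. The general case follows by induction, applying the estimate to difference quotients of $Z$ in a slightly larger ball.

(b) Let $\mathcal K$ be the Cauchy transform in the planes $y=\text{const}$, normalized by $2D\mathcal K=\Id$. On the plane $y=y_0$, the operator $2D+N$ defines a holomorphic vector bundle. This bundle is holomorphically trivial \cite[\S30]{Fo}, so there is a smooth invertible solution $Y_0$ on that plane. Extend $Y_0$ independently of $y$ and put $Y=Y_0Z$. The equation becomes $2DZ=N'Z$, with $N'=0$ at $y=y_0$.

Let $\chi$ be a cutoff in the plane variables, equal to one on $B$. For $y$ near $y_0$, the equation $Z=\Id+\mathcal K(\chi N'Z)$ is solved by a Neumann series in the bounded continuous functions. The solution is close to $\Id$ and depends smoothly on $y$. By elliptic regularity in the planes it is smooth in all variables.

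(c) Cut off $N$ and $g$ away from $\bar B$ and take $v=e^{-\mathcal KN}\mathcal K(e^{\mathcal KN}g)$.
\end{proof}

\subsection{The amplitude system}

For a given medium define
\[
n_S=\frac\rho\mu,\qquad n_P=\frac\rho m,\qquad \nu=\frac1\mu,\qquad
\sigma=\frac\rho{\mu^2},\qquad \alpha=\frac{\mu(\lambda+\mu)}m .
\]
These functions are positive and satisfy
\begin{equation}\label{eq:relations}
n_P<n_S,\qquad \alpha=\mu\,(1-n_P/n_S),\qquad \alpha\sigma=n_S-n_P .
\end{equation}

Let $\Po$ act on pairs $(u,p)$, with $p$ scalar, by the two rows
\begin{align*}
&\Delta u+\frac1\mu\Bigl[(\lambda+\mu)\nabla p+(\nabla u+\nabla u^{\mathsf T})\nabla\mu+p\nabla\lambda\Bigr]+zn_Su,\\
&\Delta p+\frac1m\Bigl[2\mu\nabla\frac m\mu\cdot\nabla p-2\mu^2\,\nabla^2\nu:\nabla u
+\Bigl(\Delta\lambda-\frac2\mu\nabla\mu\cdot\nabla\lambda\Bigr)p\Bigr]
+z\Bigl[n_Pp+\frac{\mu^2}m\nabla\sigma\cdot u\Bigr].
\end{align*}
It has the form \eqref{eq:class}. With $p=\dive u$ one has
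\begin{align*}
\Lo u&=\mu\Delta u+(\lambda+\mu)\nabla p+(\nabla u+\nabla u^{\mathsf T})\nabla\mu+p\nabla\lambda,\\
\dive\Lo u&=m\Delta p+2\nabla(\lambda+\mu)\cdot\nabla p+2\nabla\mu\cdot\Delta u+2\nabla^2\mu:\nabla u+p\Delta\lambda .
\end{align*}
The term with $\Delta u$ cancels in $\dive\Lo u-2\mu^{-1}\nabla\mu\cdot\Lo u$, and we find
\begin{equation}\label{eq:intertwine}
\Po(u,\dive u)=\So(\Lo+z\rho)u,\qquad
\So g\coloneqq\Bigl(\frac g\mu,\ \frac{\mu^2}m\dive\frac g{\mu^2}\Bigr).
\end{equation}
So every time harmonic wave gives a solution of $\Po$. Since $\Lo+z\rho$ is its own transpose, transposing \eqref{eq:intertwine} also gives a way to produce such waves:
\begin{equation}\label{eq:produce}
\Po^{\mathsf T}(v,\psi)=0\quad\Longrightarrow\quad
u=\So^{\mathsf T}(v,\psi)=\frac v\mu-\frac1{\mu^2}\nabla\frac{\mu^2\psi}m
\ \text{ solves }\ (\Lo+z\rho)u=0 .
\end{equation}

The leading equation $(2D+\Ao(\theta)+\kappa\Qo)(a,b)=0$ from \eqref{eq:conj} reads
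\begin{align}
&2Da+\frac{D\mu}\mu\,a+\kappa n_Sa+\frac{\nabla\mu\cdot a+(\lambda+\mu)b}\mu\,\theta=0,\label{eq:tra}\\
&2\frac\mu mD\Bigl(\frac m\mu b\Bigr)+\kappa n_Pb+\frac{\mu^2}m\,a\cdot\nabla(\kappa\sigma-2D\nu)=0 .\label{eq:trb}
\end{align}
For amplitudes of the form $a=\theta F/\mu$ and $b=\mu H/m$, with $F$ and $H$ scalar, these equations are equivalent to
\begin{equation}\label{eq:system}
(2D+M)\begin{pmatrix}F\\H\end{pmatrix}=0,\qquad
M\coloneqq\begin{pmatrix}\kappa n_S&\alpha\\ \kappa D\sigma-2D^2\nu&\kappa n_P\end{pmatrix}.
\end{equation}

For the rest of this section we consider two media that agree on $E$ and have property (T).

\begin{proposition}\label{prop:amplitude}
Let $Y_1$ be a smooth solution of $(2D+M_1)Y_1=0$ in $B_{R+2}$. Then there is $Y_2\in L^2(B_R)$ with $(2D+M_2)Y_2=0$ in $B_R$ and $Y_2=Y_1$ on $B_R\setminus\bar\Omega$.
\end{proposition}

\begin{proof}
Write $Y_1=(F,H)$. In Steps 1 and 2 all coefficients belong to the first medium.

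\emph{Step 1: an amplitude for the transposed system.} For $V_0=(v,m\Psi/\mu)$ and $X=\theta\cdot v/\mu$, the equation $(2D-\Ao(\theta)^{\mathsf T}+\kappa\Qo^{\mathsf T})V_0=0$ becomes
\begin{align}
&\Bigl(2D-\frac{D\mu}\mu+\kappa n_S\Bigr)v-X\nabla\mu+\mu\Psi\,\nabla(2D\nu+\kappa\sigma)=0,\label{eq:dual1}\\
&2D\Psi+\kappa n_P\Psi-\alpha X=0 .\label{eq:dual2}
\end{align}
The product of \eqref{eq:dual1} with $\theta/\mu$ is
\begin{equation}\label{eq:dual3}
2DX+\kappa n_SX+(2D^2\nu+\kappa D\sigma)\Psi=0 .
\end{equation}
We choose $\Psi=-F$ and $X=H+\kappa\sigma F$. Let $e_1,e_2$ denote the two rows of $(2D+M)Y_1$. By \eqref{eq:relations}, the left sides of \eqref{eq:dual2} and \eqref{eq:dual3} equal $-e_1$ and $e_2+\kappa\sigma e_1$. Both therefore vanish.

Fix $\xi\in\C^3$ with $\theta\cdot\xi=1$, and seek $v=\mu X\xi+v'$ with $\theta\cdot v'=0$. Then \eqref{eq:dual1} asks that a scalar operator applied to $v'$ equal a given vector field. By \eqref{eq:dual3}, this field takes values in the fixed subspace $\{w\in\C^3\mid\theta\cdot w=0\}$. We solve for $v'$ in a basis of that subspace by Lemma~\ref{lem:dbar}(c). This gives $V_0$, smooth near $\bar B_{R+1}$.

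\emph{Step 2: waves in the first medium.} By \eqref{eq:conj}, $(\Po^{\mathsf T})_hV_0=O(1)$. Lemma~\ref{lem:carleman}(b) gives a solution $V$ of $(\Po^{\mathsf T})_hV=0$ in $B_{R+1}$ with $\norm{V-V_0}=O(h)$. It is smooth by ellipticity. Part (c), applied to $V-V_0$, shows that $h\nabla V\to0$ in $L^2_{\rm loc}$. Put
\[
u_1=\So^{\mathsf T}(e^{\theta\cdot x/h}V),\qquad
U_1=h\,e^{-\theta\cdot x/h}(u_1,\dive u_1).
\]
By \eqref{eq:produce} and \eqref{eq:intertwine}, $(\Lo_1+z\rho_1)u_1=0$ and $\Po_{1,h}U_1=0$. The formula for $\So^{\mathsf T}$ shows that the vector part of $U_1$ tends to $-\theta\Psi/\mu=\theta F/\mu$ in $L^2_{\rm loc}$.

The only second order term in $\dive u_1$ is a multiple of the Laplacian of the last component of $e^{\theta\cdot x/h}V$. The last row of $\Po^{\mathsf T}(e^{\theta\cdot x/h}V)=0$ expresses this Laplacian through first order terms and terms of size $|z|$. Hence the scalar part of $U_1$ is bounded pointwise by $C(|V|+h|\nabla V|)$. Thus $U_1$ is bounded in $L^2_{\rm loc}(B_{R+1})$. By Lemma~\ref{lem:carleman}(c), so is $h\nabla U_1$.

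\emph{Step 3: transfer.} Let $u_2$ be given by (T), and put $U_2=h\,e^{-\theta\cdot x/h}(u_2,\dive u_2)$. Then $U_2-U_1$ is smooth and supported in $\bar\Omega$, and
\[
\Po_{2,h}(U_2-U_1)=(\Po_{1,h}-\Po_{2,h})U_1 .
\]
The Laplacians cancel on the right, so the right side is $O(h^{-1})$ in $L^2(B_R)$. By Lemma~\ref{lem:carleman}(a), $U_2-U_1$ is bounded in $L^2(B_R)$.

Along a sequence $h\to0$, each $U_j$ converges weakly in $L^2(B_R)$ to a limit $(a_j,b_j)$. The two limits agree outside $\bar\Omega$. Passing to the limit in $h\Po_{j,h}U_j=0$ in the sense of distributions, we see that $(a_j,b_j)$ solves \eqref{eq:tra} and \eqref{eq:trb} for the $j$th medium. We know that $a_1=\theta F/\mu_1$. Since $\lambda_1+\mu_1\ne0$, equation \eqref{eq:tra} then forces $b_1=\mu_1H/m_1$.

Finally, $\theta\times a_2$ is supported in $\bar\Omega$, and \eqref{eq:tra} gives
\[
\Bigl(2D+\frac{D\mu_2}{\mu_2}+\kappa n_{S,2}\Bigr)(\theta\times a_2)=0 .
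\]
By Lemma~\ref{lem:dbar}(a), $\theta\times a_2=0$. So we may write $a_2=\theta F_2/\mu_2$ and $b_2=\mu_2H_2/m_2$, and $Y_2=(F_2,H_2)$ is the required solution.
\end{proof}

\subsection{A gauge between the two media}

\begin{proposition}\label{prop:gauge}
For every $(\theta,\kappa)$ there is a unique smooth $2\times2$ matrix function $G$ on $\R^3$ with
\begin{equation}\label{eq:gauge}
2DG+M_2G-GM_1=0,\qquad G=\Id\ \text{ on }E .
\end{equation}
It has the form
\begin{equation}\label{eq:shape}
G=\begin{pmatrix}g(x)&0\\ r(x,\theta)+\kappa\gamma(x)&k(x)\end{pmatrix},
\end{equation}
where $g,k,\gamma$ do not depend on $(\theta,\kappa)$, and $r$ does not depend on $\kappa$.
\end{proposition}

\begin{proof}
\emph{Existence and uniqueness.} For $W=G-\Id$, the equation is
\begin{equation}\label{eq:W}
LW\coloneqq2DW+M_2W-WM_1=M_1-M_2,\qquad\supp W\subseteq\bar\Omega .
\end{equation}
The operator $L$ is of the kind treated in Lemma~\ref{lem:dbar}(a). Hence an $L^2$ solution is unique and smooth.

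Let $Y$ be an invertible solution of $(2D+M_1)Y=0$ on $B_{R+2}\cap\{y\in I\}$, as in Lemma~\ref{lem:dbar}(b), and let $\chi\in C_c^\infty(I)$. Apply Proposition~\ref{prop:amplitude} to the columns of $\chi(y)Y$, and subtract $\chi(y)Y$ from the result. We obtain $Z\in L^2$, supported in $\bar\Omega$, with
\[
(2D+M_2)Z=\chi(y)(M_1-M_2)Y .
\]
If a smooth function $\chi'$ vanishes on $\supp\chi$, then $\chi'(y)Z$ solves the homogeneous equation and so is zero. Thus $Z$ is supported where $y\in\supp\chi$. The product $ZY^{-1}$ is therefore well defined, and it satisfies $L(ZY^{-1})=\chi(y)(M_1-M_2)$. Summing over a finite partition of unity in $y$ gives a solution of \eqref{eq:W}.

\emph{Holomorphic dependence.} Parametrize the null vectors by
\[
\theta(\zeta)=\bigl(\zeta_1^2-\zeta_2^2,\ i(\zeta_1^2+\zeta_2^2),\ 2\zeta_1\zeta_2\bigr),\qquad\zeta\in\C^2\setminus\{0\}.
\]
The coefficients of $L$ and the right side $J=M_1-M_2$ are polynomials in $(\zeta,\kappa)$. By Lemma~\ref{lem:dbar}(a), $W$ is locally bounded in $(\zeta,\kappa)$ with values in every $H^k$. For two parameter values $\omega$ and $\omega'$,
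\[
L_\omega(W_{\omega'}-W_\omega)=J_{\omega'}-J_\omega-(L_{\omega'}-L_\omega)W_{\omega'} .
\]
The same estimate shows first that $W$ is continuous in the parameter, with values in every $H^k$. It then shows that the complex difference quotients of $W$ in each parameter converge in every $H^k$. Consequently, for fixed $x$, the matrix $G$ is holomorphic on $(\C^2\setminus\{0\})\times\C$. By Hartogs' theorem it extends holomorphically to $\C^3$.

\emph{Homogeneity.} For $c\in\C\setminus\{0\}$ let $S_c=\operatorname{diag}(1,c)$. From \eqref{eq:system} we read off
\[
M_j(c\theta,c\kappa)=c\,S_cM_j(\theta,\kappa)S_c^{-1}.
\]
By uniqueness, $G(c\theta,c\kappa)=S_cG(\theta,\kappa)S_c^{-1}$. Give $\zeta$ weight one and $\kappa$ weight two. Then the diagonal entries of $G$ are homogeneous of degree $0$, the upper right entry of degree $-2$, and the lower left entry of degree $2$. Their Taylor expansions at $(\zeta,\kappa)=0$ give \eqref{eq:shape}.
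\end{proof}

\subsection{The uniqueness result}

We can now identify the coefficients.

\begin{theorem}[Main uniqueness result for full field data]\label{thm:main}
Let $\Omega\subset\R^3$ be a bounded convex domain, and let two media be equal to the same constants on $E$. If $T>T_{S,2}$ and $\Data_{T,1}\subseteq\Data_{T,2}$, then
\[
(\lambda_1,\mu_1,\rho_1)=(\lambda_2,\mu_2,\rho_2).
\]
\end{theorem}

\begin{proof}
Property (T) holds by Proposition~\ref{prop:transfer}, so Proposition~\ref{prop:gauge} applies. Write $\ell=r+\kappa\gamma$ and $q_j=\kappa D\sigma_j-2D^2\nu_j$. The four entries of \eqref{eq:gauge} are
\begin{align}
2Dg+\kappa(n_{S,2}-n_{S,1})g+\alpha_2\ell&=0,\label{eq:11}\\
\alpha_2k-\alpha_1g&=0,\label{eq:12}\\
2D\ell+gq_2-kq_1+\kappa(n_{P,2}-n_{S,1})\ell&=0,\label{eq:21}\\
2Dk+\kappa(n_{P,2}-n_{P,1})k-\alpha_1\ell&=0 .\label{eq:22}
\end{align}
Fix $\theta$. These equations are polynomial identities in $\kappa$.

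\emph{The speeds.} Multiply \eqref{eq:11} by $k$ and \eqref{eq:22} by $g$, add, and use \eqref{eq:12}. This gives
\[
2D(gk)+\kappa\,(n_{S,2}+n_{P,2}-n_{S,1}-n_{P,1})\,gk=0 .
\]
Taking $\kappa=0$ and applying Lemma~\ref{lem:dbar}(a) to $gk-1$, we get $gk=1$. It follows that
\begin{equation}\label{eq:trace}
n_{S,2}+n_{P,2}=n_{S,1}+n_{P,1}.
\end{equation}
The coefficient of $\kappa^2$ in \eqref{eq:21} is $(n_{P,2}-n_{S,1})\gamma$. At a point where $\gamma\ne0$ we would have $n_{P,2}=n_{S,1}$, and hence $n_{S,2}=n_{P,1}$ by \eqref{eq:trace}. Then
\[
n_{S,2}=n_{P,1}<n_{S,1}=n_{P,2}<n_{S,2},
\]
which is impossible. So $\gamma=0$. The coefficient of $\kappa$ in \eqref{eq:11} now gives $n_{S,1}=n_{S,2}$, and \eqref{eq:trace} gives $n_{P,1}=n_{P,2}$.

\emph{The remaining factor.} The function $\eta=1-n_P/n_S$ is the same for both media and takes values in $(0,1)$. By \eqref{eq:relations}, $\alpha_j=\eta/\nu_j$. Equations \eqref{eq:12} and \eqref{eq:11}, with $k=1/g$, give
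\[
\nu_1=g^2\nu_2,\qquad r=-\frac{2\nu_2}\eta Dg .
\]
At $\kappa=0$, equation \eqref{eq:21} reads $Dr-gD^2\nu_2+g^{-1}D^2\nu_1=0$. Inserting the last two formulas, we obtain
\[
\nu_2\Bigl(1-\frac1\eta\Bigr)D(Dg)+\Bigl[2D\nu_2-D\Bigl(\frac{\nu_2}\eta\Bigr)+\nu_2\frac{Dg}g\Bigr]Dg=0 .
\]
The leading coefficient vanishes nowhere, and the bracket is a smooth function. Since $Dg$ has compact support, Lemma~\ref{lem:dbar}(a) gives $Dg=0$. Applied to $g-1$, it then gives $g=1$.

Thus $\mu_1=\mu_2$. The formulas $\rho=n_S\mu$ and $\lambda=\rho/n_P-2\mu$ complete the proof.
\end{proof}

\section{Boundary measurements}\label{sec:boundary}

Now let $\Omega\subset\R^3$ be any bounded domain with smooth boundary and outer unit normal $\mathbf n$. Let $\lambda,\mu,\rho\in C^\infty(\bar\Omega)$ satisfy \eqref{eq:positive}. The shear depth depends only on these interior values.

Let $\phi$ be smooth on $\partial\Omega\times[0,T]$ and zero near $t=0$. Let $u$ solve $\rho\,\partial_t^2u=\Lo u$ in $\Omega\times(0,T)$ with zero initial data and boundary values $\phi$. The Dirichlet-to-Neumann map is
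\[
\Lambda_T\phi\coloneqq\bigl(\lambda(\dive u)\mathbf n+\mu(\nabla u+\nabla u^{\mathsf T})\mathbf n\bigr)\big|_{\partial\Omega\times[0,T]} .
\]
We use the boundary determination theorem of Rachele \cite{Ra1}; see also \cite{dHNZ}.

\begin{lemma}\label{lem:jets}
If $\Lambda_{T,1}=\Lambda_{T,2}$ for some $T>0$, then $(\lambda_1,\mu_1,\rho_1)$ and $(\lambda_2,\mu_2,\rho_2)$ agree to infinite order on $\partial\Omega$.
\end{lemma}

When the two maps agree, we can therefore extend both triples to media on $\R^3$ that coincide on $E$. Fix such extensions, and let $\mathcal H_j=L^2(\R^3,\rho_j\,dx)$, with inner product $\langle\cdot,\cdot\rangle_j$.

\begin{proposition}\label{prop:unitary}
Suppose that $\Lambda_{T,1}=\Lambda_{T,2}$ and $T>2\max(T_{S,1},T_{S,2})$. Then there is a unitary map $\Uo\colon\mathcal H_1\to\mathcal H_2$ such that $\Uo C_1(t)=C_2(t)\Uo$ for all $t\in\R$, and $(\Uo f)|_E=f|_E$ for all $f\in\mathcal H_1$.
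\end{proposition}

\begin{proof}
Let $f\in C_c^\infty(E)$ and $u_1=C_1(t)f$. Inside $\Omega$, replace $u_1$ by the solution for the second medium with the same boundary values and zero initial data. Displacement and traction match across $\partial\Omega$ for $0\le t\le T$. The result is thus a finite energy solution of \eqref{eq:forward} for the second medium, and it equals $C_2(t)f$. By evenness in time,
\begin{equation}\label{eq:corr}
\langle C_1(t)f,f'\rangle_1=\langle C_2(t)f,f'\rangle_2\qquad\text{for }f,f'\in C_c^\infty(E),\ |t|\le T .
\end{equation}

Choose $\tau$ with $\max(T_{S,1},T_{S,2})<\tau<T/2$. We claim that the waves $C_j(t)f$, with $f\in C_c^\infty(E)$ and $|t|\le\tau$, span a dense subspace of $\mathcal H_j$. Indeed, if $w$ is orthogonal to them, then $C_j(t)w=0$ on $E$ for $|t|\le\tau$. Mollifying in time makes this solution smooth. Lemma~\ref{lem:ucp} applies to the mollified solution, and in the limit we get $w=0$.

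We have the identity
\begin{equation}\label{eq:cos}
2C_j(t)C_j(s)=C_j(t+s)+C_j(t-s).
\end{equation}
Together with \eqref{eq:corr}, it shows that $\langle C_j(r)C_j(t)f,C_j(s)f'\rangle_j$ is independent of $j$ for $|s|,|t|\le\tau$ and $|r|\le T-2\tau$. Taking $r=0$, we see that $C_1(t)f\mapsto C_2(t)f$ extends to a unitary map $\Uo$. By density, $\Uo C_1(r)=C_2(r)\Uo$ for $|r|\le T-2\tau$. By \eqref{eq:cos}, this extends to all $r$.

Finally, $\Uo f'=f'$ for $f'\in C_c^\infty(E)$. Hence $\langle\Uo f,f'\rangle_2=\langle f,f'\rangle_1$ for every $f\in\mathcal H_1$. Since $\rho_1=\rho_2$ on $E$, this means $\Uo f=f$ on $E$.
\end{proof}

\begin{theorem}[Main uniqueness result for boundary data]\label{thm:DN}
Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary. For $j=1,2$, let $\lambda_j,\mu_j,\rho_j\in C^\infty(\bar\Omega)$ satisfy \eqref{eq:positive}. If $\Lambda_{T,1}=\Lambda_{T,2}$ for some $T>2\max(T_{S,1},T_{S,2})$, then
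\[
\lambda_1=\lambda_2,\qquad\mu_1=\mu_2,\qquad\rho_1=\rho_2\qquad\text{in }\Omega .
\]
\end{theorem}

\begin{proof}
Let $\Uo$ be as in Proposition~\ref{prop:unitary}. The formula $(A_j+1)^{-1}=\int_0^\infty e^{-t}C_j(t)\,dt$ shows that $\Uo$ intertwines $A_1$ and $A_2$. Hence it preserves every space $H^{2k}$.

Let $f_1\in C_c^\infty(\R^3)$ and $f_2=\Uo f_1$. Then $f_2$ is smooth and equals $f_1$ on $E$, so $f_2\in C_c^\infty(\R^3)$. For every $T'$ we have $C_2(T')f_2=\Uo C_1(T')f_1$, and this equals $C_1(T')f_1$ on $E$.

Now take a ball $\Omega'\supset\bar\Omega$ outside which the media are constant. We have shown that $\Data_{T',1}\subseteq\Data_{T',2}$ for the body $\Omega'$ and every $T'$. Theorem~\ref{thm:main}, with $T'$ larger than the shear depth of $\Omega'$, shows that the media are equal.
\end{proof}

\begin{remark}
Some lower bound on $T$ is needed in Theorem~\ref{thm:DN}. A change of the medium in a region whose pressure travel time to $\partial\Omega$ exceeds $T/2$ does not affect $\Lambda_T$. We do not know whether the shear depth can be replaced by the smaller pressure depth.
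\end{remark}

\section{Conclusion}

We have proved that the Lam\'e parameters and the density of a smooth isotropic body in $\R^3$ are determined by dynamic boundary measurements in finite time. No condition is imposed on the rays, on the size of $\nabla\mu$, or on the set where $\lambda=2\mu$. For a convex body in a known homogeneous background, exterior pictures at two instants are enough. The injectivity of the single time transform gives access to all complex frequencies, and these separate the two wave speeds in the amplitude equation. Our argument gives no stability estimate and needs data on the whole boundary. It does not cover the plane, where the null directions do not form a continuous family.

\begin{thebibliography}{99}

\bibitem{AITY} D.~D. Ang, M.~Ikehata, D.~D. Trong and M.~Yamamoto. Unique continuation for a stationary isotropic Lam\'e system with variable coefficients. \emph{Comm. Partial Differential Equations} 23, 1998.

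\bibitem{Be} M.~I. Belishev. An approach to multidimensional inverse problems for the wave equation. \emph{Dokl. Akad. Nauk SSSR} 297, 1987.

\bibitem{BL} M.~I. Belishev and I.~Lasiecka. The dynamical Lam\'e system: regularity of solutions, boundary controllability and boundary data continuation. \emph{ESAIM Control Optim. Calc. Var.} 8, 2002.

\bibitem{Bh} S.~Bhattacharyya. Local uniqueness of the density from partial boundary data for isotropic elastodynamics. \emph{Inverse Problems} 34, 2018.

\bibitem{dHNZ} M.~V. de Hoop, G.~Nakamura and J.~Zhai. Reconstruction of Lam\'e moduli and density at the boundary enabling directional elastic wavefield decomposition. \emph{SIAM J. Appl. Math.} 77, 2017.

\bibitem{EINT} M.~Eller, V.~Isakov, G.~Nakamura and D.~Tataru. Uniqueness and stability in the Cauchy problem for Maxwell and elasticity systems. In \emph{Nonlinear Partial Differential Equations and Their Applications, Coll\`ege de France Seminar XIV}. North-Holland, 2002.

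\bibitem{ET} M.~Eller and D.~Toundykov. A global Holmgren theorem for multidimensional hyperbolic partial differential equations. \emph{Appl. Anal.} 91, 2012.

\bibitem{Es} G.~Eskin. Global uniqueness in the inverse scattering problem for the Schr\"odinger operator with external Yang--Mills potentials. \emph{Comm. Math. Phys.} 222, 2001.

\bibitem{ER} G.~Eskin and J.~Ralston. On the inverse boundary value problem for linear isotropic elasticity. \emph{Inverse Problems} 18, 2002.

\bibitem{Fo} O.~Forster. \emph{Lectures on Riemann Surfaces}. Springer, 1981.

\bibitem{He} S.~Helgason. \emph{The Radon Transform}, second edition. Birkh\"auser, 1999.

\bibitem{ISY} J.~Ilmavirta, T.~Saksala and L.~Yan. Rigidity of homogeneous Lam\'e systems. arXiv:2602.08860, 2026.

\bibitem{KSU} C.~E. Kenig, J.~Sj\"ostrand and G.~Uhlmann. The Calder\'on problem with partial data. \emph{Ann. of Math.} 165, 2007.

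\bibitem{NU} G.~Nakamura and G.~Uhlmann. Global uniqueness for an inverse boundary problem arising in elasticity. \emph{Invent. Math.} 118, 1994; erratum, 152, 2003.

\bibitem{NHKD} L.~V. Nguyen, M.~Haltmeier, R.~Kowar and N.~Do. Analysis for full field photoacoustic tomography with variable sound speed. arXiv:2112.02281, 2021.

\bibitem{Ra1} L.~V. Rachele. Boundary determination for an inverse problem in elastodynamics. \emph{Comm. Partial Differential Equations} 25, 2000.

\bibitem{Ra2} L.~V. Rachele. An inverse problem in elastodynamics: uniqueness of the wave speeds in the interior. \emph{J. Differential Equations} 162, 2000.

\bibitem{Ra3} L.~V. Rachele. Uniqueness of the density in an inverse problem for isotropic elastodynamics. \emph{Trans. Amer. Math. Soc.} 355, 2003.

\bibitem{SUV} P.~Stefanov, G.~Uhlmann and A.~Vasy. Local recovery of the compressional and shear speeds from the hyperbolic DN map. \emph{Inverse Problems} 34, 2018.

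\bibitem{SU} J.~Sylvester and G.~Uhlmann. A global uniqueness theorem for an inverse boundary value problem. \emph{Ann. of Math.} 125, 1987.

\bibitem{UZ} G.~Uhlmann and J.~Zhai. Determination of hyperelastic parameters with non-trapping wavespeeds. arXiv:2609.19594, 2026.

\end{thebibliography}

\end{document}
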